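\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\trop}{\operatorname{trop}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Degenerate twistor spaces\\[2mm] for irrational nef classes}
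\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a hyperk\"ahler manifold of $K3^{[n]}$ or generalized Kummer type. By the SYZ theorem, a nef class on a rational isotropic line in $H^2(M)$ contains a smooth semipositive form. We prove the same for every real nef class in a rational isotropic plane, and for every real nef class in a rational isotropic 3-space of standard type. No Diophantine condition is imposed. It follows that every manifold of these two types is bimeromorphic to a fiber of a degenerate twistor space, whether or not it has a Lagrangian fibration. The forms are limits of forms pulled back under Lagrangian fibrations of unbounded degree.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Semipositive forms and the SYZ conjecture for real classes}

In this paper a {\bf hyperk\"ahler manifold} is a compact, simply connected K\"ahler manifold $M$ of dimension $2n\ge4$, with $H^{2,0}(M)$ spanned by a symplectic form $\Omega$. We write $q$ for its Bogomolov--Beauville--Fujiki form. A non-zero nef class $\alpha\in H^{1,1}(M,\R)$ is {\bf parabolic} if $q(\alpha,\alpha)=0$. It is {\bf semipositive} if it contains a smooth closed $(1,1)$-form $\eta\ge0$.

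Verbitsky \cite{V1} showed that, for such a form in a parabolic class, each $\Omega+t\eta$, $t\in\C$, is holomorphically symplectic for some complex structure. These structures make up the {\bf degenerate twistor space} of $\eta$. He asked which parabolic classes are semipositive, and the construction was meant as an approach to this question.

For rational classes the answer is given by the SYZ conjecture, now a theorem \cite{EM,OA}: the class is pulled back under a Lagrangian fibration. For irrational classes there is no fibration, and semipositivity can fail \cite{FT}. We show that it holds under a condition on the position of the class relative to the lattice.

\begin{definition}
The {\bf envelope} of $\alpha\in H^2(M,\R)$ is the smallest subspace $V\subset H^2(M,\Q)$ with $\alpha\in V_\R$.
\end{definition}

An isotropic subspace has dimension at most 3. We single out some of those of dimension 3.

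\begin{definition}\label{standard}
Let $S\to B$ be either the projection of a product of two elliptic curves to a factor, or the induced fibration of its Kummer surface over $\C P^1$. Choose a simple loop in $B$. In the first case it should be non-contractible; in the second it should separate the four critical values into two pairs. Its preimage is a torus $T^3$. The image of $H_2(T^3,\Q)$ is an isotropic 3-space in $H^2(S,\Q)$, hence in the second cohomology of the generalized Kummer variety $K_n(S)$, respectively of $S^{[n]}$. Any parallel transport of this subspace is called {\bf standard}.
\end{definition}

\begin{theorem}\label{main}
Let $M$ be a hyperk\"ahler manifold of $K3^{[n]}$ or generalized Kummer type, and $\alpha$ a parabolic class. Suppose that $\alpha\in V_\R$, where $V\subset H^2(M,\Q)$ is either an isotropic plane or a standard 3-space. Then $\alpha$ is semipositive.
\end{theorem}

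\subsection{Degenerate twistor spaces without Lagrangian fibrations}

Being of type $(1,1)$ imposes two real linear conditions on a class. Hence a standard 3-space meets $H^{1,1}(M,\R)$ non-trivially for every complex structure. This has the following consequences.

\begin{corollary}\label{every}
Every hyperk\"ahler manifold of $K3^{[n]}$ or generalized Kummer type is bimeromorphic to a hyperk\"ahler manifold with a semipositive parabolic class, that is, to the central fiber of a degenerate twistor space.
\end{corollary}

\begin{corollary}\label{dense}
Let $M$ be of one of these types, and suppose that its K\"ahler cone equals its positive cone. Then semipositive classes are dense in the boundary of the K\"ahler cone, and every K\"ahler class is a finite sum of semipositive parabolic classes.
\end{corollary}

Corollary \ref{dense} applies when the Picard group is zero or is generated by an ample class, for instance to the variety of lines on a very general cubic fourfold. These manifolds have no Lagrangian fibration.

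\begin{remark}
We do not prove a converse to Theorem \ref{main}, and we make no claim about non-standard 3-spaces. The analytic part of the proof (Theorem \ref{local}) does not depend on the deformation type. Its hypothesis is verified here only for the two infinite series.
\end{remark}

\subsection{Semipositive forms and Lagrangian fibrations of large degree}

The closest earlier results concern K3 surfaces. Koike and Uehara \cite{KU} glued K3 surfaces along Levi-flat necks, and these carry irrational semipositive classes \cite{Ko}. The gluing rests on Arnol'd's linearization theorem and needs a Diophantine condition. Lequen \cite{Le} spread their Levi-flat hypersurfaces to other K3 surfaces by the ergodic method of \cite{V3}. Fu and Ouyang \cite{FO} gave an irrational parabolic class on a Kummer surface which contains more than one positive current, and asked for a systematic construction. In the opposite direction, a sufficiently generic parabolic class contains only one positive current when $b_2\ge7$ \cite{SSV}.

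We approximate $\alpha$ by classes $L/m$, where $L$ defines a Lagrangian fibration on a nearby manifold and $m\to\infty$. We then look for $n+1$ sections of $L$ whose divisors avoid, respectively, the members of a fixed open cover. This gives semipositive forms in the classes $L/m$ which are bounded in $C^\infty$.

First, we show that a family of Lagrangian tori persists under deformation, uniformly in $m$. For a single torus, persistence is Voisin's theorem \cite{Vo}. No small divisors appear, because the linearized equation is solved by an orthogonal projection. Second, on the region filled by these tori the sections of $L$ are Laurent series, and $n+1$ of them are dominated by single monomials. Third, holomorphic discs carry the non-vanishing of these sections across the singular fibers; compare the use of linking numbers in \cite{DS}.

These steps work near a Lagrangian fibration which has a {\em toric chart} (Section \ref{s3}). In Section \ref{s4} we construct toric charts from linear systems on surfaces. In Section \ref{s5} we reach all periods by Ratner's theorem, following \cite{V3}.

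\section{Basic notions}

\subsection{Periods and monodromy}

We use the Fujiki formula $\int_M v^{2n}=\mathrm{const}\cdot q(v,v)^n$ and its polarized version. We also use the local Torelli theorem, which identifies the deformation space $\Def(M)$ with an open set of periods. A parallel transport operator on $H^2$ which preserves the Hodge structures is called a {\bf Hodge transport}.

\begin{theorem}[\cite{H1,V2,Ma1}]\label{torelli}
The monodromy group has finite index in $O(H^2(M,\Z))$. Any Hodge transport $H^2(M)\to H^2(M')$ is induced by an effective cycle $Z+\sum Y_i$ on $M\times M'$, where $Z$ is the graph of a bimeromorphic map and the $Y_i$ dominate neither factor. Its inverse is induced by the transposed cycle.
\end{theorem}

\subsection{Lagrangian fibrations}

\begin{theorem}\label{syz}
A line bundle $L$ with parabolic first Chern class is a positive power of $f^*\mathcal O(1)$ for a Lagrangian fibration $f:M\to\C P^n$. In particular, $h^0(L)\ge n+1$.
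\end{theorem}

For our two deformation types this is due to Markman, Bayer--Macr\`\i, Yoshioka and Matsushita; see \cite{Ma2,Mat} and \cite[Section 2]{W}. For arbitrary type it follows from \cite{EM,OA,KOS}.

Let $f:M\to\C P^n$ be a Lagrangian fibration and $e=c_1(f^*\mathcal O(1))$. Then $f$ is flat, and for a smooth fiber $F$ the kernel of $H^2(M)\to H^2(F)$ is $e^\perp$ (see \cite{HM}). The forms $\Omega+tf^*\omega_{FS}$ define the {\bf degenerate twistor deformations} of $M$. The map $f$ remains holomorphic, with the same fibers \cite{V1}, and all these deformations are K\"ahler \cite{SV}.

\begin{remark}\label{moser}
On an affine chart of $\C P^n$ write $\omega_{FS}=d\lambda$, with $\lambda$ of type $(1,0)$. The real vector field $Y$ with $\iota_Y\Omega=tf^*\lambda$ is vertical, and its time one flow pulls $\Omega$ back to $\Omega+tf^*\omega_{FS}$. Over an affine chart, therefore, the two complex structures are isotopic along the fibers.
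\end{remark}

\subsection{Free classes}

Let $a$ be a smooth closed real $(1,1)$-form. A function $\phi$ is {\bf $a$-psh} if $a+dd^c\phi\ge0$, and {\bf $a$-pluriharmonic} if $a+dd^c\phi=0$. The following notion imitates a base point free linear system.

\begin{definition}
The class $[a]$ is {\bf free} if there are continuous $a$-psh functions $\phi_0,\dots,\phi_n$ on $M$ such that each $\phi_j$ is $a$-pluriharmonic near the set $\{\phi_j=\max_i\phi_i\}$.
\end{definition}

A free class is semipositive. Indeed, for small $\epsilon>0$ each $\phi_j$ is smooth where $\phi_j>\max_i\phi_i-\epsilon$. Hence a regularized maximum of the $\phi_j$ is smooth and $a$-psh.

\begin{lemma}\label{transfer}
Let $\gamma:H^2(M)\to H^2(M')$ be a Hodge transport. If $\alpha$ is nef and $\gamma\alpha$ is free, then $\alpha$ is free.
\end{lemma}

\begin{proof}
Let $g$ be the bimeromorphic map of Theorem \ref{torelli}; it is an isomorphism in codimension one. A component $Y_i$ acts non-trivially on $H^2$ only if it is fibered in curves over a divisor. It then sends a nef class to a non-negative multiple of this divisor. So $\gamma\alpha=g_*\alpha+D'$ and $\alpha=g^*\gamma\alpha+D$, with $D,D'$ effective. This gives $D+g^*D'=0$, hence $\gamma\alpha=g_*\alpha$.

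By the negativity lemma, the nef classes $\alpha$ and $g_*\alpha$ have the same pullback to a resolution $\tilde M$ of $g$. Pull the functions $\phi_j$ back to $\tilde M$, and add a common smooth function to account for the change of $a$. They become constant on the fibers of $\tilde M\to M$, and descend to functions with the required properties.
\end{proof}

\section{Toric charts and deformations of semipositive forms}\label{s3}

\subsection{Toric charts: a definition}

Let $f:M\to\C P^n$ be a Lagrangian fibration, with complex structure $I_0$ and symplectic form $\Omega_0$. Fix a rational class $\ell$ with $q(\ell,e)=1$. It polarizes each smooth fiber $F$, and we put
\[
\langle\xi,\xi'\rangle=n\int_F\xi\,\xi'\,\ell^{n-1}\Big/\int_F\ell^n,\qquad \xi,\xi'\in H^1(F).
\]
Given homogeneous coordinates $x_0,\dots,x_n$, let $\Log x=(\log|x_j/x_0|)_{j=1}^n$. We use the maximum norm on $\R^n$, and put
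\[
\A=\{|\Log x|\le20\},\qquad U_j=\{|x_j|\ge\exp(-40)\max_i|x_i|\},\qquad N=f^{-1}(\A).
\]
Each of the polydiscs $U_0,\dots,U_n$ contains $\A$.

Let $V\subset H^2(M,\Q)$ be a subspace strictly containing $\Q e$. Suppose that for each $j$ we are given a linear lift $V\to H^2_c(M\setminus f^{-1}U_j,\Q)$, the lift of $e$ being pulled back from $\C P^n$. Represent the lifts by closed forms $A_j(v)$ vanishing on $f^{-1}U_j$, and write $A_j(v)-A_0(v)=dB_j(v)$. The form $B_j(v)$ is closed on $N$. Denote its class by $\beta_j(v)\in H^1(N,\Q)$, and the restriction of this class to the fibers by $\gamma_j(v)$.

\begin{definition}\label{chart}
These data form a {\bf toric chart} for $V$ if $f$ is smooth over $\A$ and the following hold.
\begin{itemize}
\item[(a)] $\langle\gamma_i(v),\gamma_j(v)\rangle=0$ for all $v\in V$ and all $i,j$.
\item[(b)] There are functions $w_j=\log(x_j/x_0)+g_j$, $1\le j\le n$, with $g_j$ holomorphic on $\A$ and $|g_j|\le\delta$, such that for every $v\in V$ the 1-form $\xi\mapsto\langle\iota_\xi\Omega_0,\gamma_j(v)\rangle$ on $\A$ is a constant multiple of $dw_j$.
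\end{itemize}
Here $\delta>0$ is a small constant which depends only on $n$.
\end{definition}

A toric chart remains one on every degenerate twistor deformation. Our main analytic result is the following.

\begin{theorem}\label{local}
Let $(M,I_0,f)$ be a degenerate twistor deformation of a projective hyperk\"ahler manifold, with a toric chart for $V$. Let $(I,\alpha)\in\Def(M)\times V_\R$ be sufficiently close to $(I_0,e)$, with $\alpha$ of type $(1,1)$ for $I$. Then $\alpha$ is free on $(M,I)$.
\end{theorem}

The proof occupies the rest of this section. Write $w_j=z_j+2\pi\ii\theta_j$. For small $\delta$, the functions $(z,\theta)$ identify $\{|z|\le19\}$ with the product of a cube and $\R^n/\Z^n$.

\subsection{Cohomology of a toric chart}

Since $A_0(v)\wedge\dots\wedge A_n(v)=0$, the space $V$ is isotropic. Put $V'=V\cap\ell^\perp$. The space $H^{1,1}(M,\R)$ contains no isotropic plane, so
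\begin{equation}\label{nonzero}
q(\Omega_0,v)\ne0\quad\text{for all non-zero }v\in V'_\R .
\end{equation}

Call a form on $N$ {\bf invariant} if it is preserved by the fiberwise translations given by local flat sections of $H_1(F,\R)$. Invariant forms compute the cohomology of $N$, and $\Omega_0$ is invariant.

Take a closed invariant representative of $\ell$. The orthogonal complement of the fibers with respect to it is an invariant connection. Its curvature takes values in translations which are Hamiltonian on the fibers, hence it is flat. Using this connection, we identify invariant forms with forms on $\A$ with values in the local system $\Lambda^*H^1(F)$. In particular, $\ell|_F$ and $\gamma_j(v)$ become closed forms on $N$ which vanish on horizontal vectors. We denote the first by $\vartheta$.

\begin{lemma}\label{coh}
\begin{itemize}
\item[(i)] On $N$ one has $\ell=[\vartheta]$, $\beta_j(e)=[d\theta_j]$, and $\beta_j(v)=[\gamma_j(v)]$ for $v\in V'$.
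\item[(ii)] The map $(V')^n\to H^1(F)$, $(v_j)\mapsto\sum\gamma_j(v_j)$, is injective.
\item[(iii)] Each $\kappa\in e^\perp\subset H^2(M,\C)$ is represented on $N$ by a closed 1-form $K(\kappa)$ on $\A$ with values in $H^1(F,\C)$, linear in $\kappa$, such that
\begin{equation}\label{K}
\langle K(\kappa),\gamma_j(v)\rangle=q(\kappa,v)\frac{dw_j}{2\pi\ii}\qquad(v\in V').
\end{equation}
Moreover, $\Omega_0=K(\Omega_0)+f^*d\lambda_0$ for a 1-form $\lambda_0$ on $\A$.
\end{itemize}
\end{lemma}

\begin{proof}
Fiber integrals of classes on $M$ are classes on $\C P^n$, so in positive degree they are exact on $\A$. Apply this to $\ell^{n+1}$, and to $\kappa\ell^n$ with $\kappa\in e^\perp$. We find that the purely horizontal components of $\ell$ and of $\kappa$ are exact. Thus $\ell=[\vartheta]$. Since $\kappa|_F=0$, the class $\kappa$ is represented by its mixed component $K(\kappa)$.

Consider the line $\{x_k=x_0\text{ for all }k\ne j\}$ and the circle $c_j=\{|x_j|=|x_0|\}$ in it. The inner disc lies in every $U_k$ with $k\ne j$, and the outer disc lies in $U_j$. By Stokes' formula, for all $\kappa\in H^2(M)$ and $v\in V$,
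\[
\int_{f^{-1}c_j}\beta_i(v)\,\kappa\,\ell^{n-1}=\delta_{ij}\int_Mv\,\kappa\,\ell^{n-1}e^{n-1}.
\]
By the Fujiki formula, the last integral divided by $\int_F\ell^n$ equals $q(v,\ell)$ when $\kappa=\ell$, and $q(v,\kappa)/n$ when $\kappa\in e^\perp$. The first case gives (i). The second shows that \eqref{K} holds in the cohomology of $\A$, and this implies (ii).

By (ii), we can add the differential of a section of $H^1(F,\C)$ to $K(\kappa)$ so that \eqref{K} holds for forms. For $\Omega_0$ no correction is needed, by Definition \ref{chart}(b).
\end{proof}

Define a 2-form on $\A$ by $W(\kappa)(\xi,\xi')=\langle\iota_\xi K(\kappa),\iota_{\xi'}K(\kappa)\rangle$. It is proportional to the fiber integral of $K(\kappa)^2\vartheta^{n-1}$, hence it is exact. We can write $K(\Omega_0)=\sum dw_j\wedge K_j$, where the $K_j$ form a basis of $H^{1,0}(F)$. In particular, $W(\Omega_0)=0$.

For non-zero $v\in V'_\R$, let $\F$ be the foliation given by
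\begin{equation}\label{fol}
dz_j=0,\qquad d\theta_j+\gamma_j(v)=0\qquad(1\le j\le n).
\end{equation}
We identify $T\F$ with the vertical tangent bundle, by projection along the horizontal one. This gives the leaves an almost complex structure. The horizontal lifts of the translations $w\mapsto w+p$, $p\in\C^n$, preserve $\F$ and $\vartheta$. We denote them by $x\mapsto x+p$.

\begin{lemma}\label{leaf}
Let $\kappa\in e^\perp$ and $c=q(\kappa,v)\ne0$. On the leaves of $\F$ one has
\begin{equation}\label{restr}
K(\kappa)-c\vartheta=c^{-1}f^*W(\kappa).
\end{equation}
The leaves are K\"ahler manifolds with K\"ahler form $\vartheta$, and the forms $K_j$ are closed on them.
\end{lemma}

\begin{proof}
Put $\gamma_j=\gamma_j(v)$ and $\kappa_j=\iota_{\partial/\partial\theta_j}K(\kappa)$, so that $\langle\kappa_j,\gamma_k\rangle=c\delta_{jk}$. On the leaves, $K(\kappa)=\sum\kappa_j\wedge\gamma_j$. The vectors
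\[
\kappa_j'=\kappa_j+\frac1{2c}\sum_k\langle\kappa_j,\kappa_k\rangle\gamma_k
\]
are pairwise orthogonal, and so are the $\gamma_j$. Hence $c\vartheta=\sum\kappa_j'\wedge\gamma_j$. The left side of \eqref{restr} is therefore $\frac1{2c}\sum\langle\kappa_j,\kappa_k\rangle\gamma_j\wedge\gamma_k$, which equals the right side by \eqref{fol}.

In particular, the closed form $K(\Omega_0)-q(\Omega_0,v)\vartheta$ vanishes on all leaves. So does its derivative under the horizontal translations. By the Cartan formula, $dK_j$ vanishes on the leaves. Thus the leaves have a closed frame of $(1,0)$-forms, and their almost complex structure is integrable.
\end{proof}

\subsection{Reduction to rational classes}

Choose a lattice $\Lambda'\subset V'$ such that its elements and their images under the $\beta_j$ are integral. Put $\Lambda=\Z e\oplus\Lambda'$. By Lemma \ref{coh}, the map $\Lambda^n\to H^1(N,\Z)$, $(v_j)\mapsto\sum\beta_j(v_j)$, is injective. Let $d$ be the order of the torsion of its cokernel.

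Call $(I,\alpha)$ {\bf admissible} if $\alpha=e+v=L/m$, where $0\ne v\in V'$, $m>0$, the class $L$ is primitive in $\Lambda$ and congruent to $e$ modulo $d\Lambda$, and $L$ spans the rational Picard group of $(M,I)$. Up to scaling of $\alpha$, admissible pairs are dense among the pairs in Theorem \ref{local}.

For an admissible pair, the classes $\beta_j(L)=m[d\theta_j+\gamma_j(v)]$ are independent modulo every prime. So the leaves of $\F$ are the fibers of the map to $\R^n\times\R^n/\Z^n$ given by $z$ and by primitives of the forms $m(d\theta_j+\gamma_j(v))$. They are compact, and by Lemma \ref{leaf} they are tori. Also, near $(I_0,e)$ the class $L$ is nef, because the K\"ahler cone of $(M,I)$ is its positive cone \cite{H2}. Hence $h^0(L)\ge n+1$.

Choose $I$-$(1,1)$-forms $a\in\alpha$ depending smoothly on $(I,\alpha)$, with $a=f^*\omega_{FS}$ at $(I_0,e)$. Put $O_j=f^{-1}\{|x_j|>\exp(-3)\max_i|x_i|\}$, and consider the following property of $(I,\alpha)$:
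\begin{itemize}
\item[(P)] there are $a$-pluriharmonic functions $\phi_j$ on $O_j$ such that, on $O_i\cap O_j$, one has $\big|\phi_i-\phi_j-f^*\log|x_i/x_j|\big|\le1/4$.
\end{itemize}

\begin{proposition}\label{key}
Every sequence of admissible pairs converging to $(I_0,e)$ has a subsequence satisfying (P).
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local}]
Assume (P), and let $\phi(x)$ be the maximum of those $\phi_j(x)$ which are defined. Near $\partial O_j$ we have $\phi_j\le\phi-2$. So $\phi$ is continuous and $a$-psh on $M$, and so is $\max(\phi_j,\phi-1)$, extended by $\phi-1$. Hence $\alpha$ is free.

Normalize by $\sup\phi=0$. Then $\phi$ is bounded in $L^1$, and $\phi-4\le\phi_j\le\phi$. Being $a$-pluriharmonic, the $\phi_j$ are bounded in $C^\infty_{loc}(O_j)$. Therefore (P) is a closed condition. By Proposition \ref{key}, it holds for all admissible pairs near $(I_0,e)$, hence for their limits.
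\end{proof}

From now on we fix a sequence as in Proposition \ref{key}, omit its index, and pass to subsequences freely. We have $v\to0$ and $m\to\infty$. The symplectic forms $\Omega$ of $(M,I)$ are chosen so that $\Omega\to\Omega_0$ in $C^\infty$.

\subsection{Persistence of Lagrangian tori}

Let $\mathcal T=\{w\in\C^n:|\Re w|<17\}$ and $\mathcal T_m=\mathcal T/\frac{2\pi\ii}m\Z^n$.

\begin{proposition}\label{tori}
There is an open set $N'\subset N$ and a proper $I$-holomorphic submersion $w':N'\to\mathcal T_m$ with connected fibers, such that $[dw_j']=2\pi\ii\beta_j(\alpha)$. Every compact subset of $f^{-1}\{|z|<17\}$ is eventually contained in $N'$, and on it $\Re w'\to z$ and $dw'\to dw$.
\end{proposition}

\begin{proof}
We work on $f^{-1}\{|z|\le18\}$, and denote by $\|\cdot\|$ the Sobolev $H^{2n+4}$-norm on this fixed manifold. Let $\nabla$ be the derivative along $\F$. In Steps 1--4, $d,\partial,\bar\partial$ act along the leaves unless we say otherwise. The leaves have uniformly bounded local geometry. All constants below are independent of the term of the sequence.

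{\bf Step 1: The initial error.} Write $[\Omega]=\kappa-c\ell$ with $\kappa\in e^\perp$. Then $\kappa\to[\Omega_0]$, and $q(\Omega,\alpha)=0$ means that $c=q(\kappa,v)$. By \eqref{nonzero}, $|c|$ is comparable to $|v|$. As forms on $N$,
\begin{equation}\label{Om}
\Omega=K(\kappa)-c\vartheta+d(f^*\lambda_0+\lambda),\qquad\lambda\to0\text{ in }C^\infty .
\end{equation}
The exact form $W(\kappa)$ tends to zero, so it has a primitive which tends to zero. By \eqref{fol}, restricting a 1-form from the base to the leaves gains a factor $O(|v|)$. This compensates for $c^{-1}$ in \eqref{restr}. Therefore $\Omega|_\F=d\nu$, with $\nu\to0$ in $C^\infty$.

{\bf Step 2: The linear estimate.} Let $\Pi$ be the $L^2$-orthogonal projection onto exact 1-forms, taken on each leaf. We claim that $\|\Pi\beta\|\le C\|\beta\|$. In $L^2$ this is clear. Let $X$ be a constant horizontal field. Its flow preserves $\F$, the volume form $\vartheta^n$, and exactness. Differentiating the condition that $\beta-\Pi\beta$ is orthogonal to exact forms gives
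\[
\mathcal L_X\Pi\beta=\Pi\big(\mathcal L_X\beta+E_X(\beta-\Pi\beta)\big),
\]
where $E_X$ is the logarithmic derivative of the metric on the vertical cotangent bundle. This is a fixed smooth endomorphism. By induction, we obtain $L^2$-bounds for the horizontal derivatives of $\Pi\beta$. Their derivatives along the leaves are then bounded by the elliptic estimate for the system $d\Pi\beta=0$, $d^*\Pi\beta=d^*\beta$. Horizontal and leafwise vectors span $TN$, so the claim follows.

Decompose a leafwise 1-form as
\[
\beta=dh+\sum_j(P\beta)_jK_j+r,\qquad r\in\Lambda^{0,1},\quad\bar\partial^*r=0.
\]
Here $dh=2\Pi\beta^{0,1}$, because the leaves are K\"ahler. So $\|P\beta\|+\|r\|\le C\|\beta\|$. Moreover,
\[
\bar\partial r=(d\beta)^{0,2},\qquad\sum_j\bar\partial(P\beta)_j\wedge K_j=(d\beta)^{1,1}-\partial r.
\]
Apply the leafwise elliptic estimates to these equations and to their horizontal derivatives. They bound first $\nabla r$ and then $\nabla P\beta$. We obtain
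\begin{equation}\label{P}
\|P\beta\|+\|\nabla P\beta\|\le C(\|\beta\|+\|d\beta\|).
\end{equation}

{\bf Step 3: A fixed point.} For a small $\C^n$-valued function $p$, put $u_\tau(x)=x+\tau p(x)$ and $u=u_1$. By the homotopy formula,
\[
u^*\Omega|_\F=d\Big(\nu+\sum p_jK_j+Q(p)\Big),\qquad Q(p)=\int_0^1u_\tau^*\iota_p\Omega\,d\tau\Big|_\F-\sum p_jK_j .
\]
Both $Q(p)$ and
\[
dQ(p)=(u^*\Omega-\Omega)|_\F-\sum dp_j\wedge K_j
\]
are smooth functions of $(x,p,\nabla p)$, with uniformly bounded derivatives, which vanish for $p=0$. The linear part of $Q$ is $\iota_p(\Omega-K(\Omega_0))|_\F$. Its coefficients tend to zero in $C^\infty$, by \eqref{Om} and \eqref{fol}.

By \eqref{P} and the Sobolev composition estimates, the map $p\mapsto-P(\nu+Q(p))$ is a contraction on a small fixed ball for the norm $\|p\|+\|\nabla p\|$. Its fixed point tends to zero in this norm, hence in $C^3$. The corresponding $u$ is an embedding, and
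\[
\rho:=u^*\Omega|_\F=dr,\qquad r\in\Lambda^{0,1},\quad\bar\partial^*r=0 .
\]

{\bf Step 4: The form $\rho$ vanishes.} We have $\rho^{2,0}=0$. By the K\"ahler identities, $\rho^{1,1}=\partial r$ and $\rho^{0,2}=\bar\partial r$ have the same $L^2$-norm on each leaf.

On the other hand, at each point the holomorphically symplectic form $\Omega$ can be written as $\sum_{j=1}^n\xi_j\wedge\xi_j'$, with $\xi_j'$ close to $K_j$ on vertical vectors. So $\rho$ lies in the ideal generated by $n$ covectors close to a frame of $(1,0)$-forms. This gives the pointwise bound $|\rho^{0,2}|\le o(1)|\rho|$. Hence $\rho=0$.

A real $2n$-dimensional subspace on which $\Omega$ vanishes is complex, because its complex span is still isotropic. So the leaves of $u(\F)$ are compact complex Lagrangian submanifolds of $(M,I)$.

{\bf Step 5: The coordinates.} The forms $\zeta_j=2\pi\ii\,nc^{-1}\gamma_j(v)\wedge\vartheta^{n-1}$ are closed and uniformly bounded. Integrate $u^*\Omega\wedge\zeta_j$ along the leaves of $\F$, and divide by the integral of $\vartheta^n$. By \eqref{K}, \eqref{Om} and the homotopy formula, the result is the closed 1-form
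\begin{equation}\label{dw}
dz_j+2\pi\ii\big(d\theta_j+\gamma_j(v)\big)+d\epsilon_j .
\end{equation}
Here $\epsilon_j$ is, up to sign, the leaf average of $(f^*\lambda_0+\lambda+\sum p_kK_k+Q(p))\wedge\zeta_j$. It tends to zero in $C^1$.

Transport \eqref{dw} to $(M,I)$ by $u$. We claim that it has type $(1,0)$. A normal vector at a point of a leaf $F'$ extends to a normal field $\xi$ which moves $F'$ through leaves. The form $\iota_\xi\Omega|_{F'}$ is closed of type $(1,0)$, hence holomorphic. Since $F'$ is K\"ahler with $b_1=2n$, all holomorphic 1-forms arise in this way, and they are determined by their values at one point. So $\iota_\xi\Omega|_{F'}$, and with it its integral against $\zeta_j$, depends complex linearly on the initial vector.

Let $w_j'$ be the primitive of \eqref{dw} with real part $z_j+\Re\epsilon_j$. On the universal cover of the leaf space, $w'$ is a $C^1$-small equivariant perturbation of the identity. So it embeds the leaf space, and the image contains $\mathcal T_m$. Take for $N'$ the preimage of $\mathcal T_m$.
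\end{proof}

\subsection{Monomial sections}

\begin{proposition}\label{monomial}
Put $w_0'=0$. There are sections $s_0,\dots,s_n$ of $L$, a trivialization $\sigma$ of $L|_{N'}$, and non-zero constants $c_j$, such that
\[
s_j=c_j\exp(mw_j')(1+o(1))\,\sigma\quad\text{on }N^\circ:=f^{-1}\{|\Log x|\le12\}.
\]
\end{proposition}

\begin{proof}
The real class of $L$ vanishes on $N$, and $L$ has a non-zero section. So $L$ is trivial on the general fiber of $w'$, hence on all fibers, and it is pulled back from $\mathcal T_m$. Pullback is injective on real cohomology, since $N'$ is K\"ahler. As $\mathcal T_m$ is Stein with torsion-free cohomology, $L|_{N'}$ is trivial.

Give $L$ a metric of curvature $ma$. For a section $s$ with $\sup|s|=1$, put
\[
\phi_s=\tfrac1m\log|s|,\qquad\psi_s=\tfrac1m\log|s/\sigma| .
\]
The functions $\phi_s$ are $a$-psh and bounded in $L^1(M)$. We view $\psi_s$ as a periodic psh function on $\mathcal T$.

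{\bf Step 1: Compactness.} We choose $\sigma$ so that the $\psi_s$ are bounded in $L^1_{loc}(\mathcal T)$. The submersions $w'$ converge, so local masses and local $L^1$-norms on $\mathcal T$ are controlled by those on $M$. Since $\psi_s-\psi_{s'}=\phi_s-\phi_{s'}$, it is enough to treat one section $s$.

The exact positive currents $dd^c\psi_s$ have locally bounded mass on the fixed Stein manifold $\mathcal T_1$. So they have potentials which are bounded in $L^1_{loc}$. Average these over the deck group of $\mathcal T_1\to\mathcal T_m$. The result differs from $\psi_s$ by a pluriharmonic function on $\mathcal T_m$. Such a function is $\frac1m\log|g|$, for a holomorphic unit $g$, plus a linear function of $\Re w$ with coefficients in $[0,1)$. We absorb $g$ into $\sigma$.

We may now assume that $\frac1m\log|\sigma|$ converges. For any sequence of normalized sections, after passing to a subsequence, $\psi_s$ converges in $L^1_{loc}$. The periods tend to zero, so the limit is a convex function $\psi(\Re w)$. The limit of $\phi_s$ is $f^*\omega_{FS}$-psh, hence it comes from a psh function $G$ on $\C^n=\{x_0\ne0\}$ with $G\le\log^+|x|+O(1)$. On $\{|z|<17\}$ we get
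\begin{equation}\label{G}
G=\chi+\psi(z),
\end{equation}
where $\chi$ is pluriharmonic and does not depend on the sections.

{\bf Step 2: The slopes of $\psi$.} Denote averages over the tori $\{\Log x=y\}$ by a bar. The function $\bar G(y)$ is convex, with slopes in the simplex $\Sigma=\{\mu_j\ge0,\ \sum\mu_j\le1\}$. The function $\bar\chi$ is affine, with some slope $b$. Multiplying $\sigma$ by a fixed monomial in the $\exp(mw'_j)$, we may assume that $|b|\le1$. Then $\tilde\psi=\bar G-\bar\chi$ has slopes in $\Sigma-b$, and its Lipschitz constant is bounded in terms of $n$. In Steps 2 and 3, $C$ depends only on $n$.

We have $|z-\Log x|\le\delta$. By \eqref{G} and Jensen's inequality, $\psi\le\tilde\psi+C\delta$ on $\{|y|\le16\}$. Also, within distance $\delta$ of any $y$ there is a point $y_1$ with $\psi(y_1)\ge\tilde\psi(y)$. Extend the segment from $y$ through $y_1$ to length one, and use convexity and the upper bound at its far end. This gives $\psi\ge\tilde\psi-C\delta$ on $\{|y|\le15\}$. Consequently, all slopes of $\psi$ on $\{|y|\le14\}$ lie within $C\delta$ of $\Sigma-b$.

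{\bf Step 3: Laurent series.} For small $\delta$, the integral points within $2C\delta$ of $\Sigma-b$ lie in one integral translate of the set $\{\mu^0,\dots,\mu^n\}$ of vertices of $\Sigma$. Here $\mu^0=0$, and the other $\mu^j$ are the coordinate vectors. Multiplying $\sigma$ by another fixed monomial, we may assume that the translation is zero.

Write $s/\sigma=\sum_{\mu\in\Z^n}c_\mu\exp(m\,\mu\cdot w')$, and put
\[
\trop_s(y)=\max_\mu\big(\tfrac1m\log|c_\mu|+\mu\cdot y\big).
\]
For every fixed small $\epsilon>0$, the Cauchy estimates and a geometric series give
\[
\trop_s(y)\le\max_{\Re w=y}\psi_s\le\max_{|y'-y|\le\epsilon}\trop_s(y')+o(1).
\]
The middle term tends to $\psi(y)$ by the Hartogs lemma. So the convex functions $\trop_s$ converge locally uniformly to $\psi$. By Step 2, eventually only the exponents $\mu^0,\dots,\mu^n$ attain the maximum on $\{|y|\le13.5\}$.

Since $h^0(L)\ge n+1$, there is a normalized section $s_j$ with $c_{\mu^i}=0$ for all $i\ne j$. For this section the maximum is attained by $\mu^j$ throughout $\{|y|\le13.5\}$. On $\{|y|\le13\}$, the term with exponent $\mu$ is then at most $\exp(-\frac m2\sum_k|\mu_k-\mu^j_k|)$ times the leading term. The sum of these factors over $\mu\ne\mu^j$ tends to zero.
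\end{proof}

\subsection{Holomorphic discs and the proof of Proposition \ref{key}}

\begin{lemma}\label{discs}
The divisor $D_j$ of $s_j$ is eventually disjoint from the compact set $f^{-1}\{|x_j|\ge\exp(-4)\max_i|x_i|\}$.
\end{lemma}

\begin{proof}
Otherwise there are points $x'\in D_j$ converging to a point $x$ of this set. In the affine chart $x_j=1$, consider the line $\tau\mapsto f(x)+\tau(1,\dots,1)$. Cut it along a generic circle, centered at $\tau=0$, of radius close to $2\exp(4)$. The circle lies in the interior of $f(N^\circ)$. The inner disc lies in $U_j$, and the outer disc lies in $U_i$ for any $i\ne j$.

Suppose first that $(M,I_0)$ is projective. Since $f$ is flat, there is a compact curve through $x$ which dominates the line. The circle cuts its normalization $C$ into two parts: $C^-$ over the inner disc, and $C^+$ over the outer one. Their boundaries lie in $N^\circ$, so their intersection numbers with $D_i$ and $D_j$ are defined.

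By Proposition \ref{monomial}, the winding class of $s_i/s_j$ on $N^\circ$ is $\beta_i(L)-\beta_j(L)$. The form $A_i(L)$ vanishes on $C^+$, and $A_j(L)$ vanishes on $C^-$. Therefore
\[
D_i\cdot C^+-D_j\cdot C^+=\int_{C^+}\big(A_i(L)-A_j(L)\big)=-L\cdot C.
\]
Since $L\cdot C=D_j\cdot C^-+D_j\cdot C^+$, we obtain
\begin{equation}\label{sum}
D_j\cdot C^-+D_i\cdot C^+=0 .
\end{equation}
In general, we construct $C^\pm$ on the projective manifold and move them by the isotopies of Remark \ref{moser}. This gives $I_0$-holomorphic curves with boundary in $N^\circ$ which satisfy \eqref{sum}. We can arrange that $C^-$ passes through $x$.

Holomorphic maps of bordered curves deform freely. Indeed, let $\mathcal M\to\Def(M)$ be the universal family, and enlarge $C^\pm$ slightly to open Riemann surfaces. The graph of $C^\pm\to\mathcal M$ has a Stein neighbourhood \cite{Si}. On it we can lift the coordinate vector fields of $\Def(M)$, and find vertical fields spanning the tangent space at a given point. Their flows give $I$-holomorphic curves close to $C^\pm$, with the one close to $C^-$ passing through $x'$.

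For these curves the first term of \eqref{sum} is positive, and the second is non-negative. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{discs}, $\phi_{s_j}$ is $a$-pluriharmonic on a fixed neighbourhood of $\bar O_j$. It converges smoothly there to a function pulled back from $\C P^n$. By Proposition \ref{monomial}, we can add constants so that $\phi_{s_i}-\phi_{s_j}\to z_i-z_j$ on $N^\circ$, where $z_0=0$.

The limit of $\phi_{s_i}-\phi_{s_j}-f^*\log|x_i/x_j|$ is thus pluriharmonic near $f(\bar O_i\cap\bar O_j)$, and bounded by $2\delta$ on $f(N^\circ)$. For fixed $x_i,x_j$, the other coordinates range over a polydisc whose distinguished boundary lies in $f(N^\circ)$. By the maximum principle, the bound $2\delta$ holds throughout. This gives (P) if $\delta<1/8$.
\end{proof}

\section{Toric charts from linear systems on surfaces}\label{s4}

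\subsection{Dominant sections}\label{dom}

Let $(S,\Omega_S)$ be a projective K3 or abelian surface, and $H$ a line bundle with $h^0(H)=n+1$. We use two classical kinds of Lagrangian fibration $f:M\to|H|$ (see \cite{Mu,Be,Ma2,W}).
\begin{itemize}
\item[(I)] There is an elliptic fibration $\pi:S\to B$, the bundle $H$ is pulled back from $B$, $M$ is $S^{[n]}$ or $K_n(S)$, and $f(Z)=\pi^*\pi_*Z$.
\item[(II)] $S$ has Picard number one, $H$ is ample, and $f$ is the support map on the moduli space of stable sheaves with a primitive Mukai vector $(0,H,k)$. For abelian $S$ we take a fiber of the Albanese map. This is a {\bf Beauville--Mukai system}.
\end{itemize}
In both cases the general curve $C\in|H|$ is smooth. The map $f$ is smooth over such curves. Its fiber $F$ is a torsor under the Jacobian of $C$ or, for abelian $S$, under the kernel of the map from the Jacobian to $S$. As a polarized space, $H^1(F)$ is the orthogonal complement of the image of $H^1(S)$ in $H^1(C)$.

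For $C=\{s=0\}$ and a tangent vector $\dot s$ to $|H|$, the form $\iota_{\dot s}\Omega|_F$ is a fixed multiple of $\operatorname{Res}_C(\dot s\,\Omega_S/s)$.

The universal subscheme in case (I), or the normalized $\mathrm{ch}_2$ of a quasi-universal sheaf in case (II), defines a map $\Phi$ from $H^\perp\subset H^2(S,\Q)$ to $H^2(M,\Q)$. This correspondence is supported on the incidence set $\{(x,y):y\in f(x)\}$. In case (I), $\Phi$ is the usual embedding. In case (II), it induces a Hodge isometry $H^\perp\cong e^\perp/e$.

\begin{definition}
Let $T_0,\dots,T_n\subset S$ be oriented tori in a class $t\in H^\perp$, with $0<\int_{T_j}|\Omega_S|\le2|\int_{T_j}\Omega_S|$. A basis $s_0,\dots,s_n$ of $H^0(H)$ is {\bf $R$-dominant} for these tori if $|s_j|>R|s_i|$ on $T_j$ for all $i\ne j$.
\end{definition}

Suppose that we have such a basis, with $R$ large in terms of $n$. Write sections as $s=\sum x_js_j$. We check the conditions of Definition \ref{chart} for the class $\Phi(t)$.

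The singular curves lie in a hypersurface whose degree is bounded in terms of $n$. In the coordinates $\Log x$, its equation has a dominant monomial outside a bounded number of slabs of bounded width. So we can rescale the $s_j$ by bounded factors to make $f$ smooth over $\A$.

For $x\in U_j$ the curve $\{s=0\}$ misses $T_j$. Applying the correspondence to the cycle $T_j$, we therefore get a lift of $\Phi(t)$ to $H^2_c(M\setminus f^{-1}U_j)$. Let $Y_j$ be a 3-chain with boundary $T_j-T_0$. On $F\times C$ the mixed component of the correspondence is the Poincar\'e class. Hence $\gamma_j(\Phi(t))$ is, up to sign, the projection to $H^1(F)$ of the class dual to $Y_j\cap C$.

By the residue theorem, the 1-form in Definition \ref{chart}(b) is a multiple of $\dot s\mapsto\int_{T_j-T_0}\dot s\,\Omega_S/s$. Let $\mu_j$ be the complex measure $\Omega_S|_{T_j}$, normalized to have integral one. Then this 1-form is a multiple of $dw_j$, where
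\begin{equation}\label{g}
g_j=\int_{T_j}\log\frac s{x_js_j}\,d\mu_j-\int_{T_0}\log\frac s{x_0s_0}\,d\mu_0=O(1/R).
\end{equation}
So (b) holds. Condition (a) is checked separately in each of the two constructions below.

\subsection{Hilbert schemes and generalized Kummer varieties}

\begin{proposition}\label{three}
For a suitable surface $S$ as in Definition \ref{standard}, the fibration (I) has a toric chart for the standard subspace.
\end{proposition}

\begin{proof}
Let $\tau$ be a coordinate on the base, and $E$ the smooth fiber. In the K3 case, place the critical values at $\pm\rho^{\pm1}$, with $\rho$ very small, and take $s_j=R^{-j^2}\tau^j$. Over $\rho<|\tau|<1/\rho$ the surface is a product with fiber $E$. As $\rho\to0$, the form $\Omega_S$ converges to the product of $d\tau/\tau$ and a holomorphic form on $E$.

In the abelian case, take $B=\C^*/R^{2(n+1)\Z}$ and the theta functions $s_j=\sum_{i\equiv j}R^{-i^2}\tau^i$, with congruence modulo $n+1$.

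For a closed geodesic $c\subset E$, put $T_j=c\times\{|\tau|=R^{2j}\}$. Our basis is $R/3$-dominant for these tori. As $c$ runs over a basis of $H_1(E)$, the classes $\Phi(t)$ and $e$ span the standard subspace. The functions \eqref{g} do not depend on $c$, so (b) holds for all of it.

Take for $Y_j$ the product of $c$ and an annulus. The curve $C$ is a union of copies of $E$, and on each copy $Y_j\cap C$ is a multiple of $c$. This property survives the projection to $H^1(F)$, and it is linear in $c$. This proves (a).
\end{proof}

All pairs of a surface and a loop in Definition \ref{standard}, of a given kind, are deformation equivalent. So every standard subspace is a parallel transport of the one in Proposition \ref{three}.

\subsection{Beauville--Mukai systems}

\begin{proposition}\label{two}
Fix a connected component of the moduli of marked polarized surfaces $(S,H)$, and a Mukai vector as in (II). Let $t\in H^\perp$ be primitive and isotropic, and let $y$ be a real class orthogonal to $H$ and $t$, with $y^2=H^2$. Then this component contains a surface of Picard number one with period $x+\ii y$, for some real $x$, whose Beauville--Mukai system has a toric chart for $\Q e+\Q\Phi(t)$.
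\end{proposition}

The tori will be special Lagrangian fibers. The proof uses a weak form of the concentration of sections on Bohr--Sommerfeld fibers (compare \cite{Ha}). We need it for all types of singular fibers.

\begin{proof}
{\bf Step 1: The surfaces.} In the same component of marked K3 surfaces or tori, take $S^\vee$ with a holomorphic 2-form $\varpi$ of class $y+\ii H$. Changing the sign of $t$, and the marking by reflections, we may assume that $t$ is nef. It is then the fiber class of an elliptic fibration $\pi:S^\vee\to B$.

Let $\kappa$ be a very general K\"ahler class with $\kappa\cdot t=1$. Let $\omega_\epsilon$ be the Ricci-flat form in the class $x=\epsilon\kappa+c_\epsilon t$, where $c_\epsilon$ is determined by $x^2=H^2$. Hyperk\"ahler rotation gives a surface $S$ with K\"ahler form $\Im\varpi$ and holomorphic form $\Omega_S=\omega_\epsilon+\ii\Re\varpi$. For all but countably many $\epsilon$ it has Picard number one. We let $\epsilon\to0$ through such values. The form $\Omega_S$ is positive on the fibers of $\pi$.

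We use the following known facts. The diameter of $S$ is $O(\epsilon^{-1/2})$ \cite{T}. Over compact sets of regular values, $\omega_\epsilon$ is $(1+o(1))$-bi-Lipschitz to the semi-flat metric \cite{GTZ,HT,TWY}. The latter has flat fibers of area $\epsilon$, and base $(B,\epsilon^{-1}\omega_B)$, where $\omega_B$ is the direct image of the volume form.

Let $B_r$ be the $\omega_B$-disc of small radius $r$ around any fixed point $b\in B$. By Kodaira's list of singular fibers, $\omega_B$ is comparable near $b$ to a cone metric, possibly multiplied by a logarithm, and the modulus of the fibers grows at most logarithmically. So $B_r$ has area at most $Cr^2$. Over $B_{2r}\setminus B_r$, the fibers have injectivity radius at least $r_\epsilon=c\sqrt{\epsilon/|\log r|}$.

{\bf Step 2: A section has no zeros near its maximum.} Give $H$ a metric of curvature $\Im\varpi$, and fix $R$. Let $p\in S$ be points with $\pi(p)\to b$. We claim that for some $r>0$ and all small $\epsilon$, any section with $|s(p)|=1$ and $\sup|s|\le1+R$ has no zeros in $\pi^{-1}B_r$.

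Put $D=r/\sqrt\epsilon$, and let $\mathcal B$ be the ball of radius $4D$ around $p$. For small $\epsilon$,
\[
\pi^{-1}(B_{2r}\setminus B_r)\subset\mathcal B\subset\pi^{-1}B_{5r}.
\]
The second inclusion follows from the semi-flat approximation. For the first, the Bishop--Gromov inequality bounds the volume of the ball of radius $D$ from below, independently of $\epsilon$. So this ball is not contained in $\pi^{-1}B_{r'}$ for some fixed $r'\ll r$, and outside $\pi^{-1}B_{r'}$ the approximation applies. In particular, $\operatorname{Vol}\mathcal B\le Cr^2$.

The Laplacian of $\log|s|$ is $2\pi$ times the area measure of the curve $\{s=0\}$, minus a universal constant. Integrate this identity against the heat kernel based at $p$, up to time $D^2$. The Li--Yau lower bound for the heat kernel \cite{LY} gives
\[
\operatorname{Area}(\{s=0\}\cap\mathcal B)\le C\big(1+D^{-2}\log(1+R)\big)\operatorname{Vol}\mathcal B\le Cr^2 .
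\]

Suppose that a component of this curve meets $\pi^{-1}B_r$. It is not contained in $\pi^{-1}B_{2r}$, where the K\"ahler form $\Im\varpi$ is exact. So it crosses the annular region. Along the way it passes through the centers of at least $cD/r_\epsilon$ disjoint balls of radius $r_\epsilon/2$, each uniformly bi-Lipschitz to a Euclidean ball. By the monotonicity lemma for holomorphic curves, each ball contributes area at least $cr_\epsilon^2$. The total is at least $cr/\sqrt{|\log r|}$. For small $r$ this exceeds $Cr^2$, and the claim follows.

{\bf Step 3: Fekete points.} Choose $p_0,\dots,p_n\in S$ which maximize the norm of the determinant of the evaluation map on $H^0(H)$. The corresponding Lagrange basis satisfies
\[
\sup|s_j|=|s_j(p_j)|=1,\qquad s_i(p_j)=0\quad(i\ne j).
\]
Passing to a subsequence, assume that $\pi(p_j)\to b_j$. Step 2 applies to $s_j+\lambda s_i$ for all $|\lambda|\le R$. Hence $|s_j|>R|s_i|$ over a disc around $b_j$. Let $T_j$ be a smooth fiber over this disc. Our basis is $R$-dominant for these tori.

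It remains to check (a). Take for $Y_j$ the preimages of arcs from $\pi(T_0)$ to $\pi(T_j)$ which meet only at their origin. Since $C$ misses $T_0$, the cycles $Y_j\cap C$ are disjoint. This settles the K3 case.

In the abelian case, these cycles pair to zero with $\pi^*H^1(B)$. This subspace of $H^1(S)\subset H^1(C)$ is Lagrangian in $H^1(S)$, because $H\cdot t=0$. So the components of our classes in $H^1(S)$ are pairwise orthogonal. Hence so are their components in $H^1(F)$.
\end{proof}

\section{Monodromy orbits}\label{s5}

\subsection{Moving a class towards a toric chart}

\begin{theorem}\label{move}
Let $M$ be of $K3^{[n]}$ or generalized Kummer type, and let $\alpha$ lie on the boundary of the positive cone in $H^{1,1}(M,\R)$. Suppose that its envelope $V$ is an isotropic plane or a standard 3-space. Then there is a Hodge transport $\gamma:H^2(M)\to H^2(M')$ such that $\gamma\alpha$ is free.
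\end{theorem}

\begin{proof}
Let $G$ be the group of real isometries which preserve $V_\R$, have determinant one on it, and act trivially on $E=V^\perp/V$. It is an extension of $SL(V_\R)$ by a unipotent group $U$. The latter has abelianization $V\otimes E$ and commutator subgroup $\Lambda^2V$. The monodromy operators in $G$ form a lattice $\Gamma$.

It suffices to show that the closure of $\Gamma\cdot([\Omega],\alpha)$ contains, up to scaling, a pair $([\Omega_0],e)$ as in Theorem \ref{local}, on a marked deformation of $M$. The local Torelli theorem then provides $M'$.

Let $P=\langle\Re\Omega,\Im\Omega\rangle$, and identify $\mathfrak{so}(q)$ with $\Lambda^2H^2(M,\R)$. The unipotent group
\[
Z=\exp\big(\alpha\wedge(\R\alpha+P)^\perp\big)\subset G
\]
fixes $\alpha$ and $[\Omega]$. By Ratner's theorem \cite{R,Sh}, the closure of $\Gamma Z$ is $\Gamma G'$, where $G'$ is the identity component of the real points of the smallest $\Q$-subgroup containing $Z$. So our orbit closure contains $G'\cdot([\Omega],\alpha)$.

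The Lie algebra of $G'$ is rational. Its image in $\mathfrak{sl}(V)$ contains $\alpha\otimes\xi$ for every $\xi\in V_\R^*$ with $\xi(\alpha)=0$. It also contains the Galois conjugates of these elements. The conjugates of $\alpha$ span $V_\C$, so $G'$ maps onto $SL(V_\R)$. The image of $G'\cap U$ in $V\otimes E$ is therefore $V\otimes E_1$, for a rational subspace $E_1$ containing the image of $(V_\R+P)^\perp$ in $E_\R$. Taking commutators, we get $\Lambda^2V\subset G'$.

{\bf The case $\dim V=3$.} The form $q$ is negative semidefinite on $V^\perp$. So for any period, $q(\Omega,\cdot)$ maps $V_\R$ onto $\C$. For our period its kernel is $\R\alpha$. It follows that $E_1=E$ and $G'=G$.

The group $G$ is transitive on the periods with a given value of $q(\Omega,\bar\Omega)$. Indeed, an element of $SL(V_\R)$ matches their restrictions to $V$. Witt's theorem then gives an isometry which matches the periods and fixes $V$ pointwise. Its action on $E$ can be cancelled by an isometry of a complement to $\R\alpha$ in $(V_\R+P)^\perp$.

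So the orbit closure contains the period of the manifold of Proposition \ref{three}. The class $\alpha$ goes to a multiple of $e$. The multiple is positive, because $G$ is connected.

{\bf The case $\dim V=2$.} Multiplying $\Omega$ by a constant, we may assume that $y=[\Im\Omega]$ is orthogonal to $V$. Then $E_1$ contains the hyperplane $y^\perp\subset E_\R$.

If $E_1=E$, then $G'=G$, and we put $y_0=y$. Otherwise $G'\cap U$ acts trivially on the affine plane $y+V_\R$. The resulting action of $SL(V_\R)$ on this plane has a fixed point $y_0$. The vector $y-y_0$ is $Z$-invariant, hence proportional to $\alpha$. In both cases $y\in y_0+\R\alpha$. The stabilizer of $y_0$ in $G'$ maps onto $SL(V_\R)$ and contains $\exp(V_\R\wedge(V_\R+\R y_0)^\perp)$.

Choose a basis $e,t$ of the lattice of integral classes in $V$. Using this stabilizer, we can send $\alpha$ to any positive multiple of $e$. The period then lies in $e^\perp$, and modulo $e$ it has the form $x+\ii y_0$. The choice of the multiple rescales $q(x,t)$ by an arbitrary positive factor. The group $\exp(t\wedge(V_\R+\R y_0)^\perp)$ is transitive on the possible $x$ with given $q(x,t)$. Thus, modulo $e$, we obtain every period with imaginary part $y_0$ for which $e$ lies in the closure of the positive cone.

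A very general deformation of $M$ with $e$ in the closure of the positive cone has a Lagrangian fibration with class $e$, by Theorem \ref{syz}. This fibration is deformation equivalent to a Beauville--Mukai system \cite{Ma2,W}. This identifies $e^\perp/e$ with $H^\perp$, and the periods just described with periods of one component of marked polarized surfaces.

Scale $\Omega$ so that $y_0^2=H^2$, and let $\Omega_1$ be the symplectic form of the system given by Proposition \ref{two}. The orbit closure contains a pair $([\Omega_1]+ce,\ c'e)$ with $c\in\C$ and $c'>0$. Its first member is the period of a degenerate twistor deformation of that system, and Theorem \ref{local} applies.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
If the envelope of $\alpha$ is a line, use Theorem \ref{syz}. Otherwise Theorem \ref{move} applies. By Lemma \ref{transfer}, the nef class $\alpha$ is free, hence semipositive.
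\end{proof}

\begin{proof}[Proof of Corollary \ref{every}]
Choose a standard $V$, and a non-zero class $\alpha\in V_\R\cap H^{1,1}(M,\R)$ in the closure of the positive cone. If its envelope has dimension at least 2, apply Theorem \ref{move}.

Suppose that $\alpha$ is proportional to a rational class. The walls of the K\"ahler chambers are given by integral classes of bounded square \cite{AV}, so only finitely many of them separate $\alpha$ from a K\"ahler class. Hence a Hodge transport makes $\alpha$ nef, and Theorem \ref{syz} applies.

In either case we get a semipositive parabolic class on a manifold $M'$, which is bimeromorphic to $M$ by Theorem \ref{torelli}. By \cite[Section 3]{V1}, a semipositive form in this class defines a degenerate twistor space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Since $b_2\ge7$, the real isotropic 3-spaces form a connected flag variety of $SO(3,b_2-3)$. A lattice acts minimally on a flag variety, so the standard subspaces are dense in it. The map $V\mapsto V\cap H^{1,1}(M,\R)$ is a continuous surjection from this variety onto the set of isotropic lines in $H^{1,1}(M,\R)$. Each of these lines contains a nef ray, and the first assertion follows from Theorem \ref{main}.

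The convex hull of a dense set of boundary rays contains the interior of the positive cone. This gives the second assertion.
\end{proof}

\end{document}
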